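\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The cubic NLS in 4D beyond the energy space]{Global well-posedness and scattering beyond the energy space for the defocusing cubic NLS in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

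\begin{abstract}
We prove global well-posedness, scattering, and uniform $L^6_{t,x}$ bounds for the defocusing energy-critical NLS on $\R^4$ for all data in the critical Besov spaces $\dot B^1_{2,q}$ with $q\le 6$. The data may be large, non-radial, and of infinite energy. The range is optimal, since the $L^6_{t,x}$ bound fails for every $q>6$. The case $q=2$ contains the theorem of Ryckman and Visan.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the defocusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=|u|^2u,\\
u(0)=u_0,
\end{cases}
\end{equation}
for $u:\R\times\R^4\to\C$. The rescaling $u(t,x)\mapsto\lambda u(\lambda^2t,\lambda x)$ maps solutions to solutions and preserves the conserved energy
$$
E(u)=\int_{\R^4}\tfrac12|\nabla u|^2+\tfrac14|u|^4\,dx .
$$
The energy space $\dot H^1=\dot B^1_{2,2}$ belongs to an increasing family of scaling-critical spaces, with norms
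$$
\|f\|_{\dot B^1_{2,q}}=\Bigl(\sum_{M\in2^{\mathbb Z}}M^q\|P_Mf\|_{L^2}^q\Bigr)^{1/q}.
$$
For $q>2$ these contain functions of infinite energy and infinite mass. We ask for which $q$ the large-data theory in $\dot H^1$ remains valid.

\begin{definition}[Solution]\label{D:sol}
Let $1\le q<\infty$ and let $I\ni0$ be an interval. A \emph{solution} to \eqref{nls} in $\dot B^1_{2,q}$ is a function $u\in C(I;\dot B^1_{2,q})$ that belongs to $L^6_{t,x}(J\times\R^4)$ for each compact $J\subset I$ and satisfies
$$
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-s)\Delta}|u(s)|^2u(s)\,ds\qquad(t\in I).
$$
\end{definition}

Our main result is the following.

\begin{theorem}[Global well-posedness and scattering]\label{T:main}
Let $1\le q\le6$ and $u_0\in\dot B^1_{2,q}(\R^4)$. Then \eqref{nls} has a unique global solution in $\dot B^1_{2,q}$, and
\begin{equation}\label{main bound}
\int_\R\int_{\R^4}|u(t,x)|^6\,dx\,dt\le C,\qquad\sup_{t\in\R}\|u(t)\|_{\dot B^1_{2,q}}\le C\|u_0\|_{\dot B^1_{2,q}},
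\end{equation}
where $C$ depends only on an upper bound for $\|u_0\|_{\dot B^1_{2,6}}$. There are $u_\pm\in\dot B^1_{2,q}$ with
$$
\|u(t)-e^{it\Delta}u_\pm\|_{\dot B^1_{2,q}}\to0\quad\text{as}\quad t\to\pm\infty .
$$
Conversely, each $u_+\in\dot B^1_{2,q}$ is the asymptotic state of exactly one global solution, and likewise for $u_-$.
\end{theorem}

The exponent $6$ cannot be increased.

\begin{proposition}[Optimality]\label{P:sharp}
If $6<q<\infty$, there are arbitrarily small $u_0\in\dot B^1_{2,q}$ for which \eqref{nls} has no solution in $C([0,T];\dot B^1_{2,q})\cap L^6_{t,x}([0,T]\times\R^4)$ for any $T>0$.
\end{proposition}

For example, Theorem~\ref{T:main} applies to every multiple of $|x|^{-1}\langle\log|x|\rangle^{-\alpha}$ with $\alpha>\frac16$. The kinetic energy of this function is infinite for $\alpha\le\frac12$, and so is its potential energy for $\alpha\le\frac14$. The theorem also adds to the finite-energy theory, because the constant in \eqref{main bound} does not depend on the energy. We do not address whether large data with $q>6$ give global solutions in some class weaker than $L^6_{t,x}$.

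For data in $\dot H^1(\R^4)$, global well-posedness and scattering are due to Bourgain \cite{B99} in the radial case and to Ryckman and Visan \cite{RV} in general. Visan \cite{V} later gave a shorter proof, based on the long-time Strichartz estimates of Dodson \cite{D12}. For other dimensions see \cite{CKSTT,Tao,V07}, and for the focusing equation see \cite{D19,KM,KV,SZ}. All of these arguments start from an a priori bound in $\dot H^1$.

Outside the energy space, Planchon \cite{P} constructed global solutions for small data in the critical spaces $\dot B^{s}_{2,\infty}$. There are also results for randomized data \cite{DLM,KMV,Sp}, for data in modulation spaces \cite{Sch}, and for special classes of large data \cite{BSW}. For the energy-critical wave equation, Germain \cite{G} treated infinite-energy perturbations of finite-energy data under a smallness condition that depends on the energy. A condition of this type does not reach all of $\dot B^1_{2,q}$, since making the perturbation smaller makes the energy of the remainder larger. To our knowledge, no earlier result for \eqref{nls} covers all data in $\dot B^1_{2,q}$ for any $q>2$.

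\subsection{Outline of the proof}

It suffices to bound smooth solutions in terms of the $\dot B^1_{2,6}$ norm of their data. We will show that, on suitable time intervals, the solution is large only in a window of about $L$ dyadic frequencies. The energy in the window, say $A^2$, is then almost conserved. The difficulty is that $L$ depends on $A$, while $A$ grows with $L$.

At each time, some frequency $N$ in the window carries an $\dot H^1$ norm of size at most $\eta\sim AL^{-1/2}$. In the manner of Bourgain \cite{B98}, we write $u=w+v$, where $w$ is the solution generated by the frequencies below $N$. In Section~\ref{S:mass} we prove that the mass of $v$ is almost conserved, provided
$$
\eta^2A\sqrt{\log A\,\log\log A}\ll1 .
$$
This is the main estimate of the paper. The mass flux is cubic in $v$, whereas the interaction Morawetz inequality of \cite{CKSTT04} controls expressions of degree four and six. We use the Duhamel formula to bound the flux by the geometric mean of these two expressions.

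In Section~\ref{S:quiet} we iterate this estimate to find a time at which the nonlinear part of the solution is dispersed at all frequencies above $N$. The remote past is handled by the dispersive estimate, as in Lin--Strauss \cite{LS} and Tao \cite{Tao}.

In Section~\ref{S:bounds} we close the argument. The condition above amounts to
$$
A^6L^{-2}\ll(\log L\,\log\log L)^{-1}.
$$
For data in $\dot B^1_{2,6}$ the left side is summable over dyadic $L$, and the right side is not. So a suitable window exists. This is why the logarithms in Section~\ref{S:mass} must be tracked with care.

\section{Notation and useful lemmas}

We write $X\lesssim Y$ if $X\le CY$ with $C$ absolute, and we set $F(u)=|u|^2u$. The symbol $\|\cdot\|_p$ denotes the $L^p(\R^4)$ norm, and $L^pL^r(I)$ stands for $L^p_tL^r_x(I\times\R^4)$.

All frequencies are dyadic. The operator $P_{\le M}$ has symbol $\varphi(\xi/M)$, where $\varphi$ is smooth, radially nonincreasing, equal to $1$ for $|\xi|\le1$, and zero for $|\xi|\ge2$. We put $f_{\le M}=P_{\le M}f$, $f_{>M}=f-f_{\le M}$, and $f_M=P_Mf=f_{\le M}-f_{\le M/2}$. Elements of Besov spaces are understood to satisfy $f=\sum f_M$. Besides Bernstein's inequality, we use the standard embeddings
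$$
\dot B^{2/3}_{3,6}\subset L^6,\qquad\dot B^1_{2,4}\subset L^4,\qquad\dot B^1_{2,\infty}\subset\dot B^{1/3}_{3,\infty}\subset L^{4,\infty}.
$$
A \emph{smooth solution} is a solution with data in $H^\infty$. By \cite{RV,V} and persistence of regularity, it belongs to $C^1(\R;H^\infty)$. We use no bounds from those papers.

We will use the dispersive estimate $\|e^{it\Delta}f\|_r\lesssim|t|^{-2+4/r}\|f\|_{r'}$ for $r\ge2$, and the following form of the Strichartz inequality.

\begin{lemma}[Strichartz inequality, \cite{KT}]
Let $\cN=L^1L^2+L^{3/2}_{t,x}+L^2L^{4/3,2}$. If $iu_t+\Delta u=G$ on $I\ni t_0$, then the norms of $u$ in $L^\infty L^2$, $L^6L^{12/5}$, $L^3_{t,x}$, and $L^2L^{4,2}$ over $I$ are $\lesssim\|u(t_0)\|_2+\|G\|_{\cN(I)}$.
\end{lemma}

For a nonnegative sequence $(c_M)$ we define the frequency envelope
$$
\tilde c_M=\sum_\mu\min(M/\mu,\mu/M)^{3/4}c_\mu .
$$
Then $\|\tilde c\|_{\ell^q}\lesssim\|c\|_{\ell^q}$ and $\sum_{\mu\ge M/8}\frac M\mu\tilde c_\mu\lesssim\tilde c_M$.

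\begin{lemma}[Recurrence]\label{L:rec}
Suppose that $a_M\ge0$, that $a_M/(1+M^{2/3})$ is bounded, and that $a_M\le c_M+\eps\sum_{\mu\ge M/8}\frac M\mu a_\mu$ for all $M$. If $\eps$ is small, then $a_M\le2\tilde c_M$.
\end{lemma}

\begin{proof}
The envelope $\tilde a_M$ is finite and satisfies $\tilde a_M\le\tilde c_M+C\eps\tilde a_M$.
\end{proof}

Most of our estimates for the nonlinearity rest on the relations
\begin{equation}\label{para}
\begin{gathered}
P_MF(f)=P_M\bigl[F(f)-F(f_{\le M/16})\bigr],\\
|F(f)-F(f_{\le M/16})|\lesssim\bigl(|f|^2+|f_{\le M/16}|^2\bigr)\sum_{\mu\ge M/8}|f_\mu| .
\end{gathered}
\end{equation}

\begin{lemma}[Fixed-time bounds]\label{L:fixed}
Suppose $c_M:=M\|f_M\|_2\le A$ for all $M$. Then $\|f_{\le M}\|_r\lesssim_rAM^{1-4/r}$ for $r>4$, and
\begin{align}
\|F(f)-F(f_{\le M})\|_{16/15}&\lesssim A^2\sum_{\mu>M}\mu^{-3/4}c_\mu,\label{F high}\\
\|P_MF(f)\|_r&\lesssim A^2\tilde c_MM^{3-4/r}\qquad(r\ge\tfrac{16}{15}).\label{F crude}
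\end{align}
\end{lemma}

\begin{proof}
The first claim follows from Bernstein's inequality. For \eqref{F high}, sum the bounds $\|F(f_{\le\mu})-F(f_{\le\mu/2})\|_{16/15}\lesssim\|f_\mu\|_2(A\mu^{1/8})^2$, which use the first claim with $r=32/7$. Then \eqref{para} and Bernstein's inequality give \eqref{F crude}.
\end{proof}

The local theory is phrased in the norms
\begin{gather*}
\|u\|_{X(I)}=\|u\|_{L^6(I;\dot B^{2/3}_{3,6})},\qquad\|u\|_{Y(I)}=\|u\|_{X(I)}+\|u\|_{L^\infty(I;\dot B^{1/3}_{3,\infty})},\\
\|u\|_{\cB(I)}=\bigl\|M\|u_M\|_{L^\infty L^2(I)}\bigr\|_{\ell^6}.
\end{gather*}
Note that $X$ controls $L^6_{t,x}$, and $Y$ also controls $L^\infty L^{4,\infty}$.

\begin{lemma}[Small solutions]\label{L:small}
We have $\|e^{it\Delta}f\|_{Y(\R)}\lesssim\|f\|_{\dot B^1_{2,6}}$ and, for $t_0\in I$,
\begin{equation}\label{tri}
\Bigl\|\int_{t_0}^te^{i(t-s)\Delta}(u_1\bar u_2u_3)(s)\,ds\Bigr\|_{Y(I)}\lesssim\prod_{k=1}^3\|u_k\|_{X(I)}.
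\end{equation}
If $u$ is a smooth solution and $\|e^{i(t-t_0)\Delta}u(t_0)\|_{X(I)}\le\eps$ with $\eps$ small, then $\|u\|_{X(I)}\le2\eps$ and $\|u-e^{i(t-t_0)\Delta}u(t_0)\|_{Y(I)}\lesssim\eps^3$.
\end{lemma}

\begin{proof}
The first bound follows from Strichartz and Bernstein. In $P_M(u_1\bar u_2u_3)$ some factor has frequency $\gtrsim M$. Placing it in $L^3$ and the others in $L^6$ shows that the product lies in $L^2_t\dot B^{2/3}_{3/2,6}$. On functions of frequency $M$, the norm of $e^{it\Delta}$ from $L^{3/2}$ to $L^3$ is $\lesssim\min(M^{4/3},|t|^{-2/3})$. The Hardy--Littlewood--Sobolev and Cauchy--Schwarz inequalities in time now give the two parts of \eqref{tri}. The last claim follows by continuity.
\end{proof}

\begin{lemma}[Persistence]\label{L:persist}
Let $u$ be a solution in $\dot B^1_{2,q}$ on $I\ni t_0$, and let $c_M=M\|u_M(t_0)\|_2$. If $\|u\|_{L^6_{t,x}(I)}$ is small, then
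\begin{equation}\label{persist}
M\|P_MF(u)\|_{L^{3/2}_{t,x}(I)}\lesssim\|u\|_{L^6_{t,x}(I)}^2\,\tilde c_M .
\end{equation}
If $\|u\|_{L^6_{t,x}(I)}\le S$, then $\|u\|_{X(I)}+\|u\|_{\cB(I)}\le C(S)\|c\|_{\ell^6}$ and
$$
\bigl\|M\|u_M\|_{L^\infty L^2(I)}+M\|P_MF(u)\|_{L^{3/2}_{t,x}(I)}\bigr\|_{\ell^q}\le C(S)\|c\|_{\ell^q}.
$$
\end{lemma}

\begin{proof}
We may take $I$ compact, so that $a_M=M\|u_M\|_{L^3_{t,x}}$ is $O_u(M^{2/3})$. By \eqref{para}, the left side of \eqref{persist} is $\lesssim\|u\|_{L^6_{t,x}}^2\sum_{\mu\ge M/8}\frac M\mu a_\mu$. Strichartz and Lemma~\ref{L:rec} give $a_M\lesssim\tilde c_M$, hence \eqref{persist}. The other claims follow by subdividing $I$ and applying Strichartz.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sharp}]
Let $\hat\phi\ge0$ be the symbol of $P_1$, and put
$$
u_0=\eps\sum_{k\ge1}k^{-1/6}2^k\phi(2^kx)\in\dot B^1_{2,q}.
$$
For $M=2^k$ we have $\tilde c_M\lesssim\eps k^{-1/6}$. Also $\Re[e^{it\Delta}P_Mu_0](0)\gtrsim\eps k^{-1/6}M$ for $0\le t\le M^{-2}/4$. Suppose there is a solution, and shrink $T$ until its $L^6_{t,x}$ norm is small. For large $k$ and these $t$, \eqref{persist}, Strichartz, and Bernstein give
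$$
\|u(t)\|_6\gtrsim M^{-2/3}\|u_M(t)\|_\infty\gtrsim\eps k^{-1/6}M^{1/3}.
$$
So $[M^{-2}/16,M^{-2}/4]$ contributes $\gtrsim\eps^6/k$ to $\|u\|^6_{L^6_{t,x}}$. The sum over $k$ diverges, which is a contradiction.
\end{proof}

\section{Almost conservation of the high-frequency mass}\label{S:mass}

From now on, $A$ is a sufficiently large power of two and
$$
\omega=\sqrt{\log A\,\log\log A}.
$$

\begin{proposition}[Mass of a difference of solutions]\label{P:mass}
Let $u,w$ be smooth solutions and $v=u-w$. Let $J$ be a compact interval with $|J|\le A^{4000}$, and suppose $\|v(t_0)\|_2\le1$ at an endpoint $t_0$ of $J$. Assume that on $J$,
\begin{gather}
\|\nabla(v_{\le A^3}-v_{\le A})\|_{L^\infty L^2}+\sup_{M>A}M\|v_M\|_{L^\infty L^2}\lesssim A,\label{hyp v}\\
\begin{aligned}
\|w\|_{L^2L^\infty}&\le c,&\qquad\|w\|_{L^\infty_{t,x}}&\le h:=\frac c{A\omega},\\
\|w\nabla w\|_{L^1L^\infty}&\le1,&\|\nabla w\|_{L^\infty_{t,x}}&\le A^{-5/4},
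\end{aligned}\label{hyp w}
\end{gather}
where $c>0$ is small, depending only on the implicit constant in \eqref{hyp v}. Then
$$
\|v\|_{L^\infty L^2(J)}\le2\quad\text{and}\quad\|v\|_{L^3_{t,x}(J)}^3\le A^2.
$$
\end{proposition}

By time reversal we take $t_0=\inf J$. By continuity we may assume $\|v\|_{L^\infty L^2(J)}\le2$, provided we improve this bound at $\sup J$. Then on $J$,
\begin{equation}\label{v bounds}
\|\nabla v_{\le A^3}\|_2\lesssim A,\quad\|v_M\|_2\lesssim\min(1,A/M),\quad\|v\|_{\dot H^{1/2}}^2\lesssim A,\quad\|v\|_3^3\lesssim A^2 .
\end{equation}

Put $\rho=|v|^2$, $j=\Im(\bar v\nabla v)$, and $D(x,y)=v(y)\nabla v(x)-v(x)\nabla v(y)$. With $\eps=1/\log A$ and $\vartheta(r)=\min(r,1/r)^\eps$, define
\begin{align*}
\cP(t)&=\iint\frac{\rho(x)^2\rho(y)}{|x-y|}\,dx\,dy,\\
\cK(t)&=\iint\frac{\vartheta(|x-y|)}{|x-y|}|D(x,y)|^2+\frac{\rho(x)\rho(y)}{|x-y|^3}\,dx\,dy,
\end{align*}
and
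$$
\cM=\int_J(\cP+\eps\cK)\,dt,\qquad Z=\|v\|^3_{L^3_{t,x}(J)}.
$$
The interaction Morawetz identity will control $\cM$. We first bound $Z$ and the mass flux in terms of $\cM$.

\subsection{Local quantities}
Let $R=A^{100000}$. Since $R^\eps$ is an absolute constant,
\begin{equation}\label{theta}
\vartheta(r)/r\gtrsim\min(R,\,r^{-1},\,R^{20}r^{-2}).
\end{equation}
Below, $Q$ ranges over the dyadic cubes of side length $\ell=\ell_Q\in[R^{-1},R^{20}]$, and $y_Q$ is the center of $Q$. Let $0\le\chi_Q\le1$ be a smooth bump adapted to $Q$, equal to $1$ on $10Q$ and supported in $12Q$. At each time set
$$
m_Q=\int\chi_Q\rho,\quad\xi_Q=\frac1{m_Q}\int\chi_Qj,\quad e_Q=\int\chi_Q|(\nabla-i\xi_Q)v|^2+\frac{m_Q}{\ell^2},\quad s_Q=\int_Q|v|^3,
$$
with $\xi_Q=0$ if $m_Q=0$. The vector $\xi_Q$ minimizes $\int\chi_Q|(\nabla-i\xi)v|^2$. Expanding the square gives
$$
\iint\chi_Q(x)\chi_Q(y)|D|^2=2m_Q\int\chi_Q|(\nabla-i\xi_Q)v|^2-\frac12\Bigl|\int\rho\nabla\chi_Q\Bigr|^2 .
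$$
Hence $m_Qe_Q\lesssim\iint_{12Q\times12Q}\bigl(|D|^2+\ell^{-2}\rho(x)\rho(y)\bigr)$. Also $s_Q^2\le\int_Q\rho^2\int_Q\rho$. Summing over $Q$ and using \eqref{theta}, we find
\begin{equation}\label{cubes}
\sum_Q\frac{m_Qe_Q}{\ell_Q}\lesssim\cK,\qquad\sum_Q\frac{s_Q^2}{\ell_Q}\lesssim\cP .
\end{equation}

The function $v$ solves $iv_t+\Delta v=G$ with $G=F(v+w)-F(w)$. We extend $G$ by zero outside $J$ and split it according to whether $|v|<|w|$:
\begin{equation}\label{G split}
G=G_1+G_2,\qquad|G_1|\lesssim|w|^2|v|,\qquad|G_2|\lesssim|v|^3 .
\end{equation}
Write $v=v^{(1)}+v^{(2)}$, where
$$
v^{(2)}(t)=-i\int_{1/R}^\infty e^{i\tau\Delta}G_2(t-\tau)\,d\tau .
$$
We claim that
\begin{equation}\label{v1}
\|v^{(1)}\|_{L^3_{t,x}(J)}+\|P_{>R}v^{(2)}\|_{L^3_{t,x}(J)}\lesssim1 .
\end{equation}
Since $\|G_1\|_{L^1L^2}\lesssim1$, Strichartz and Minkowski handle the free evolution of $v(t_0)$ and the contribution of $G_1$ with $\tau\ge1/R$. The rest of $v^{(1)}$ is $-i\int_0^{1/R}e^{i\tau\Delta}G(t-\tau)\,d\tau$. By \eqref{v bounds}, Duhamel's formula, and Bernstein, its component at frequency $M$ has $L^2$ norm $\lesssim\min(A/M,R^{-1}A^2(1+M^2))$. Its $L^3_x$ norm is therefore $\lesssim A^2R^{-1/9}\le|J|^{-1/3}$. Finally, $\|v_{>R}\|_3\lesssim AR^{-1/3}\le|J|^{-1/3}$. This proves \eqref{v1}.

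\subsection{The cubic spacetime norm}

\begin{lemma}[A dispersive estimate]\label{L:disp}
Let $s,t\in J$, $R^{-1}\le\tau\le A$, and $g=|v(t)|v(t)$. Then
$$
\int|v(s)|^3\,|e^{-i\tau\Delta}g|\,dx\lesssim\tau^{-1}\sqrt{\cP(s)\cK(t)}+R^{-1}\|v(s)\|_3^3 .
$$
\end{lemma}

\begin{proof}
We evaluate $s_Q$ at time $s$ and the other local quantities at time $t$. Only the scales $\ell_0\le\ell\le\ell_1$ are used, where $\ell_0\sim\sqrt\tau$ and $\ell_1=R^{20}$. Put $x_Q=y_Q-2\tau\xi_Q$ if $\ell_Q<\ell_1$, and $x_Q=y_Q$ if $\ell_Q=\ell_1$. We first prove
\begin{equation}\label{pointwise}
\begin{gathered}
|e^{-i\tau\Delta}g(x)|\lesssim R^{-1}+\frac1\tau\sum_{Q:\,|x-x_Q|\le4\ell_Q}\beta_Q,\\
\text{where}\quad\beta_Q=\min\Bigl(\frac{\sqrt{m_Qe_Q}}{\ell_Q},\frac{m_Q}\tau\Bigr).
\end{gathered}
\end{equation}

Fix $x$, and call $Q$ \emph{resonant} if $|x-x_Q|\le4\ell_Q$. At each scale take a smooth partition of unity $\psi_Q\ge0$ subordinate to the cubes $2Q$. Let $\psi_\ell$ be the sum of the $\psi_Q$ over the resonant cubes of side $\ell$, and let $\Psi_\ell=\prod_{\ell\le\ell'\le\ell_1}\psi_{\ell'}$. Then $|\nabla\Psi_\ell|\lesssim\ell^{-1}$. We insert
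$$
1=(1-\psi_{\ell_1})+\sum_{\ell_0\le\ell<\ell_1}\Psi_{2\ell}(1-\psi_\ell)+\Psi_{\ell_0}
$$
into the integral $\tau^{-2}\int e^{-i|x-y|^2/4\tau}g(y)\,dy$.

The first cutoff is supported where $|y-x|\ge2\ell_1$. We have $\|g(\cdot+z)-g\|_1\lesssim|z|^{1/2}\|v\|_{\dot H^{1/2}}$. So with $\mu=R^{10}$ we get $\|g_{>\mu}\|_1\lesssim AR^{-5}$ and $\|\nabla g_{\le\mu}\|_1\lesssim R^{10}$. We bound the part $g_{>\mu}$ trivially and integrate by parts once for $g_{\le\mu}$. The total is $O(R^{-1})$.

The last cutoff contributes $\tau^{-2}m_Q\lesssim\beta_Q/\tau$ for each resonant cube of side $\ell_0$.

A middle cutoff is a sum of terms $\Psi_{4\ell}\psi_Q\psi_{Q'}$. Here $Q$ is resonant of side $2\ell$, and $Q'$ is one of $O(1)$ non-resonant cubes of side $\ell$ with $2Q\cap2Q'\ne\emptyset$. In particular $\chi_{Q'}\le\chi_Q$, so that $m_{Q'}\le m_Q$ and $e_{Q'}\lesssim e_Q$. On $2Q'$ the phase $\xi_{Q'}\cdot y-|x-y|^2/4\tau$ has gradient of size at least $\ell/\tau$ and Hessian $O(1/\tau)$. One integration by parts bounds the contribution of this term by a multiple of
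$$
\frac1{\tau\ell}\int_{2Q'}\Bigl(|(\nabla-i\xi_{Q'})g|+\frac{|g|}\ell\Bigr)\lesssim\frac{\sqrt{m_Qe_Q}}{\tau\ell}.
$$
It is also trivially $O(\tau^{-2}m_Q)$. This proves \eqref{pointwise}.

Now integrate \eqref{pointwise} against $|v(s)|^3$. At each scale $\ell$ we split the $x$ integral into cubes of side $\ell$. By Cauchy--Schwarz and \eqref{cubes}, it remains to show that
\begin{equation}\label{pairs}
\sum_\ell\ \sum_{\substack{\ell_Q=\ell_{Q'}=\ell\\|x_Q-x_{Q'}|\le10\ell}}\ell\,\beta_Q\beta_{Q'}\lesssim\cK(t).
\end{equation}
Let $d=|y_Q-y_{Q'}|$. The pairs with $d\le100\ell$ contribute $\lesssim\sum_Qm_Qe_Q/\ell_Q\lesssim\cK(t)$. If $d>100\ell$, then $\ell<\ell_1$ and $|\xi_Q-\xi_{Q'}|\ge d/4\tau$. We have
$$
m_Qm_{Q'}(\xi_Q-\xi_{Q'})=\iint\chi_Q(x)\chi_{Q'}(y)\Im\bigl(\overline{v(x)v(y)}\,D\bigr),
$$
so Cauchy--Schwarz gives
$$
\ell\,\beta_Q\beta_{Q'}\le\frac{\ell\,m_Qm_{Q'}}{\tau^2}\lesssim\frac\ell{d^2}\iint\chi_Q(x)\chi_{Q'}(y)|D|^2 .
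$$
In this integral $|x-y|\sim d$. Summing over the pairs and over $\ell\le\min(d,R^{20})$, and using \eqref{theta}, we obtain \eqref{pairs}.
\end{proof}

We apply the lemma to $Z=\int_J\langle v^{(1)}+v^{(2)},|v|v\rangle\,dt$. By \eqref{v1}, $v^{(1)}$ contributes $O(Z^{2/3})$. By the dispersive estimate, the part of $v^{(2)}$ with $\tau\ge A$ contributes $O(Z/A)$. By Lemma~\ref{L:disp}, the rest contributes $\lesssim AZ/R+\log A\,(\int_J\cP)^{1/2}(\int_J\cK)^{1/2}$. In particular,
\begin{equation}\label{Z}
Z\lesssim1+\cM\log^2A .
\end{equation}

\subsection{The mass flux}
Estimating the flux by $hZ$ would lose too many logarithms to reach $q=6$. The next lemma loses only the factor $\omega$. We write $\delta_zf=f(\cdot+z)-f$ and $\delta_z^2f=\delta_zf+\delta_{-z}f$.

\begin{lemma}[Flux estimate]\label{L:flux}
Let $|b(t,x)|\lesssim1$. Suppose that for each $t$ there is a positive measure $\nu$ of mass $O(1)$ such that, for all $x$ and $z$,
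$$
|\delta_zb(x)|^2+|\delta_z^2b(x)|\lesssim\nu_z(x):=\int\min\Bigl(1,\frac{|z|^2}{|x-y|^2}\Bigr)\,d\nu(y).
$$
Then
$$
\Bigl|\int_J\int\rho\,v\,\bar w\,b\,dx\,dt\Bigr|\lesssim h\bigl(\log^4A+\omega\cM\bigr).
$$
\end{lemma}

\begin{proof}
By \eqref{Z} and Young's inequality, errors of size $h(1+Z^{2/3}+Z/\log^2A)$ are acceptable. We decompose the factor $v$. The parts $v^{(1)}$ and $P_{>R}v^{(2)}$ are acceptable by \eqref{v1}. Let $\lambda_0\sim1/\log A$. The kernel of $P_{\le\lambda_0}e^{i\tau\Delta}$ is $O(\min(\lambda_0^4,\tau^{-2}))$. Hence $\|P_{\le\lambda_0}v^{(2)}\|_{L^1L^\infty}\lesssim\lambda_0^2Z$, which is acceptable too.

There remain the $O(\log A)$ frequencies $\lambda_0<\lambda\le R$. For each of them, let $z$ run over the four standard basis vectors divided by $\lambda$. The symbol of $\sum_z\delta_z^2$ does not vanish on the support of $P_\lambda$. So $P_\lambda=\sum_z\delta_z^2T_\lambda$, where the symbol of $T_\lambda$ is a fixed smooth annular bump evaluated at $\xi/\lambda$. Thus we must estimate
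$$
\sum_\lambda\sum_z\int_J\int|\delta_z^2(\rho b\bar w)|\,|T_\lambda v^{(2)}|\,dx\,dt .
$$

Put $f=|v|$ and $\gamma=\log^{-3}A$. We have
$$
\delta_z^2\rho=2f\delta_z^2f+\sum_\pm(\delta_{\pm z}f)^2,\qquad\delta_z^2(\rho b)=b\,\delta_z^2\rho+\rho\,\delta_z^2b+\sum_\pm\delta_{\pm z}\rho\;\delta_{\pm z}b .
$$
Also $|\delta_z\rho\,\delta_zb|\lesssim(\delta_zf)^2+\rho|\delta_zb|^2$, and $|\delta_{\pm z}w|\le h\gamma$ by \eqref{hyp w}. Distinguishing whether $|\delta_z^2f|\le\gamma f$ or not, we obtain
$$
\sum_z|\delta_z^2(\rho b\bar w)|\lesssim h\gamma\sum_z\bigl(\rho+\rho(\cdot+z)+\rho(\cdot-z)\bigr)+hH_\lambda,
$$
where
$$
H_\lambda=\sum_z\Bigl[\sum_\pm(\delta_{\pm z}f)^2+\rho\,\nu_z+\min\bigl(f|\delta_z^2f|,\,\gamma^{-1}|\delta_z^2f|^2\bigr)\Bigr].
$$
By H\"older and \eqref{v1}, the terms with the factor $h\gamma$ contribute $\lesssim h\gamma(1+Z)\log A$ in total, which is acceptable.

We claim that for each cube $Q$,
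\begin{equation}\label{H}
\sum_{\lambda\ge1/\ell_Q}\lambda\int_QH_\lambda\lesssim\sqrt{m_Qe_Q\log\log A}.
\end{equation}
The left side depends only on the values of $f$ in $3Q$. After multiplying $f$ by a cutoff, we may assume $\|f\|_2^2\le m:=m_Q$ and $\|\nabla f\|_2^2\lesssim e:=e_Q$, since $|\nabla|v||\le|(\nabla-i\xi_Q)v|$. The first term of $H_\lambda$ contributes $\lesssim\sum_\lambda\min(\lambda m,e/\lambda)\lesssim\sqrt{me}$. So does the second, by Hardy's inequality and the bound $\sum_\lambda\lambda\nu_z(x)\lesssim\int|x-y|^{-1}d\nu(y)$. For the third, let $d_\lambda=\lambda\sum_z\|\delta_z^2f\|_2$. By Plancherel, $\sum d_\lambda^2\lesssim e$. This term contributes
$$
\lesssim\sum_\lambda\min\bigl(\lambda m,\ \sqrt m\,d_\lambda,\ \gamma^{-1}e/\lambda\bigr).
$$
We use the first entry for $\lambda\le\sqrt{e/m}$ and the third for $\lambda\ge\gamma^{-1}\sqrt{e/m}$. For the $O(\log\log A)$ frequencies in between, we use the second entry and Cauchy--Schwarz. This proves \eqref{H}.

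By stationary phase, the kernel of $T_\lambda e^{i\tau\Delta}$ is bounded by a multiple of
$$
\frac{\lambda^2}{(\lambda^{-1}+\lambda\tau+|x|)^2}\lesssim\sum_{\ell\ge1/\lambda}\frac{\lambda^2}{\ell^2}\,1_{\tau\le\ell/\lambda}\,1_{|x|\le\ell}.
$$
Since $\|H_\lambda\|_1\lesssim1$, the scales $\ell>R^{20}$ contribute $O(hR^{-19}Z)$. On a cube $Q$ of side $\ell\le R^{20}$, the contribution of the scale $\ell$ to $|T_\lambda v^{(2)}(t)|$ is $\lesssim\lambda s_Q^*(t)/\ell$. Here $s_Q^*$ is the Hardy--Littlewood maximal function in time of $1_J\int_{3Q}|v|^3$. By \eqref{H}, Cauchy--Schwarz, the maximal theorem, and \eqref{cubes}, these scales contribute at most a multiple of
\begin{align*}
h\int_J\sum_Q\frac{s_Q^*}{\ell_Q}\sqrt{m_Qe_Q\log\log A}\,dt
&\lesssim h\sqrt{\log\log A}\,\Bigl(\int_J\cP\Bigr)^{1/2}\Bigl(\int_J\cK\Bigr)^{1/2}\\
&\le h\omega\cM .\qedhere
\end{align*}
\end{proof}

\subsection{The interaction Morawetz identity}

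\begin{proof}[Proof of Proposition~\ref{P:mass}]
Let $W=\frac14|v+w|^4-\frac14|w|^4-\Re(\overline{F(w)}v)$ and $p=\Re(\bar vG)-2W$. By the chain rule, $\mathcal R:=2\Re(\bar G\nabla v)-2\nabla W$ contains no derivative of $v$. The local conservation laws read
\begin{align*}
\partial_t\rho&=-2\operatorname{div}j+2\Im(\bar vG),\\
\partial_tj_k&=-2\partial_l\Re(\partial_k\bar v\,\partial_lv)+\tfrac12\partial_k\Delta\rho-\partial_kp+\mathcal R_k .
\end{align*}
Expanding the polynomials gives
\begin{equation}\label{sources}
\begin{gathered}
\Im(\bar vG)=-\rho\Im(v\bar w)+O(\rho|w|^2),\\
p\ge\tfrac14\rho^2-C\rho|w|^2,\qquad|\mathcal R|\lesssim(|v|^3+\rho|w|)|\nabla w| .
\end{gathered}
\end{equation}

Let $a$ be a radial weight with $a'(r)=1+r^\eps/(1+r^\eps)$. For $1\le k\le3$, the $k$th derivative of $a'$ is $O(\eps r^{-k})$. Also $a''\ge\eps\vartheta(r)/4r$. Since $\eps$ is small,
$$
|\nabla a|\le2,\qquad\nabla^2a\gtrsim\frac{\eps\vartheta(r)}r\,\mathrm{Id},\qquad\Delta a\sim\frac1r,\qquad-\Delta^2a\sim\frac1{r^3}.
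$$
Put $\Pi(y)=\int\nabla a(x-y)\cdot j(x)\,dx$. We integrate by parts and complete the square as in Planchon--Vega \cite{PV}. With $a$ evaluated at $x-y$, this gives
\begin{equation}\label{morawetz}
\begin{aligned}
\frac d{dt}\int\rho\,\Pi
&=\iint\bigl(a_{kl}\Re(\bar D_kD_l)-\Delta^2a\,\rho(x)\rho(y)\bigr)\\
&\quad+\iint\bigl(\Delta a\;p(x)+\nabla a\cdot\mathcal R(x)\bigr)\rho(y)+2\int\Im(\bar vG)\,\Pi .
\end{aligned}
\end{equation}

By Hardy's inequality and interpolation, multiplication by $\nabla a(\cdot-y)$ is bounded on $\dot H^{1/2}$. So \eqref{v bounds} gives $|\Pi|\lesssim A$. If $\Pi'$ is defined like $\Pi$ with $v_{\le A^3}$ in place of $v$, then likewise
$$
|\Pi-\Pi'|\lesssim\|v\|_{\dot H^{1/2}}\|v_{>A^3}\|_{\dot H^{1/2}}\lesssim1 .
$$
We have $|\delta_z\nabla a(x)|^2+|\delta_z^2\nabla a(x)|\lesssim\min(1,|z|^2/|x|^2)$. Therefore Lemma~\ref{L:flux} applies to $b=\Pi'/A$, with $d\nu=A^{-1}|v_{\le A^3}||\nabla v_{\le A^3}|\,dy$. Also, since $r^{-1}\le1+r^{-3}$, the negative part of $p$ contributes $O(\|w\|_\infty^2(1+\cK))$ to \eqref{morawetz}.

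Integrating \eqref{morawetz} over $J$ and using \eqref{hyp w} and \eqref{sources}, we conclude that
$$
\cM\lesssim A+h^2\cM\log A+(A^{-5/4}+h)Z+Ah\bigl(\log^4A+\omega\cM\bigr).
$$
Recall that $Ah\omega=c$ is small. In view of \eqref{Z}, it follows that $\cM\lesssim A$ and $Z\le A^2$. Finally, \eqref{sources} and Lemma~\ref{L:flux} with $b=1$ give
$$
\|v(\sup J)\|_2^2\le1+Cc^2+Ch(\log^4A+\omega A)\le1+Cc .
$$
This improves the bootstrap assumption and completes the proof.
\end{proof}

\section{Times of dispersion}\label{S:quiet}

Set $\kappa=A^{300}$ and $K=\kappa^{10}$. Let $\eta$ be a power of two with $\eta^2\sim c'/(A\omega)$, where $c'$ is a small absolute constant.

\begin{definition}[Bounded solutions and gaps]
A smooth solution $u$ is \emph{$A$-bounded} on $I$ if $\|u\|_{\cB(I)}\le A^2$ and
$$
\sum_{N\le M\le A^3N}M^2\|u_M(t)\|_2^2\le A^2\quad\text{for all $N$ and all $t\in I$}.
$$
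A frequency $N$ is a \emph{gap} at time $t_0$ if the numbers $c_M=M\|u_M(t_0)\|_2$ satisfy
$$
\tilde c_N\le\eta\quad\text{and}\quad\sum_{N/K^2\le M\le2N}c_M\le A^{-1/4}.
$$
\end{definition}

Throughout this section, $u$ is $A$-bounded on $I$, and $J\subset I$ is a compact interval of length $KN^{-2}$ with $t_0$ as one of its endpoints.

\begin{proposition}[Existence of a time of dispersion]\label{P:quiet}
Suppose $N$ is a gap at time $t_0$. Then there is $t_1\in J$ such that, for every $s\in I$ with $s\le t_1$,
$$
u(t_1)=P_{\le N/K}u(t_1)+P_{>N}e^{i(t_1-s)\Delta}u(s)+r,\qquad\|e^{i(t-t_1)\Delta}r\|_{Y([t_1,\infty))}\lesssim A^{-1/4}.
$$
\end{proposition}

The proof is an iteration, each stage of which starts from one of two hypotheses:
\begin{itemize}
\item[(a)] $N$ is a gap at time $t_0$;
\item[(b)] $\|e^{i(t-t_0)\Delta}u_{\le N}(t_0)\|_{L^2L^\infty(J)}\le A^{-20}$.
\end{itemize}
Let $w$ be the smooth solution with $w(t_0)=u_{\le N}(t_0)$, let $v=u-w$, and put
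$$
\|f\|_*=\sum_MM\min(1,KM/N)\|f_M\|_2 .
$$

\begin{lemma}[Splitting]\label{L:split}
Under either hypothesis we have, on $J$,
$$
\|v\|_{L^\infty L^2}\lesssim A/N,\quad\|v\|^3_{L^3_{t,x}}\lesssim A^5N^{-3},\quad\|w\|_{L^2L^\infty}\le1,\quad\sup_J\|w\|_*\le A^2 .
$$
In case {\rm(a)}, $\sup_J(\|w\|_*+N\|v\|_2)\lesssim A^{-1/4}$. In case {\rm(b)}, $\|w\|_{L^2L^\infty}\le2A^{-20}$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be either $\|\cdot\|_*$ or one of the norms $\sum_MM^k\|f_M\|_2$ with $k=2,3,4$. By \eqref{para},
\begin{equation}\label{tame}
\|F(w)\|\lesssim\|w\|_\infty^2\|w\| .
\end{equation}
By Gronwall's inequality, $\|w(t)\|\lesssim\|w(t_0)\|$ as long as $\|w\|_{L^2L^\infty}\le1$. Strichartz and Bernstein give $\|e^{it\Delta}f_M\|_{L^2L^\infty(J)}\lesssim M\min(1,M|J|^{1/2})\|f_M\|_2$. Hence $\|e^{it\Delta}f\|_{L^2L^\infty(J)}\lesssim\|f\|_*$, and for $t'\in J'\subset J$,
\begin{equation}\label{w lin}
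\|w-e^{i(t-t')\Delta}w(t')\|_{L^2L^\infty(J')}\lesssim\|w\|_{L^2L^\infty(J')}^2\sup_{J'}\|w\|_* .
\end{equation}
We have $\|w(t_0)\|_*\lesssim A^{-1/4}$ in case (a), and $\|w(t_0)\|_*\lesssim A\log A$ in case (b). A continuity argument now gives all the claims about $w$, with $\|w\|_{L^2L^\infty}\lesssim A^{-1/4}$ in case (a). It also gives
\begin{equation}\label{w reg}
\sup_J\sum_MM^k\|w_M\|_2\lesssim\tilde c_NN^{k-1}\quad(k=2,3,4),\qquad\|\nabla w\|_{L^2L^\infty}\lesssim\tilde c_NN .
\end{equation}

We next apply Proposition~\ref{P:mass}. Note that $\|v(t_0)\|_2\le\tilde c_N/N$ and $\tilde c_N\lesssim A$. After a dyadic rescaling we may assume that $N=\eta$ in case (a), that $N\sim A$ in case (b), and that $\|v(t_0)\|_2\le1$ in both. Then $|J|\le A^{4000}$. Also \eqref{hyp v} holds, because $u$ is $A$-bounded and $\|\Delta w\|_2\lesssim A^2$.

In case (a), \eqref{w reg} gives $\|w\|_{L^\infty_{t,x}}+\|\nabla w\|_{L^2L^\infty}\lesssim\eta^2$ and $\|\nabla w\|_{L^\infty_{t,x}}\lesssim\eta^3$. So \eqref{hyp w} holds if $c'$ is small.

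In case (b), \eqref{w reg} and the equation give $\|w_t\|_{L^\infty_{t,x}}\lesssim A^6$. Together with $\|w\|_{L^2L^\infty}\le2A^{-20}$, this implies $\|w\|^3_{L^\infty_{t,x}}\lesssim A^{-34}$. Then $\|\nabla w\|_\infty^2\lesssim\|w\|_\infty\|\nabla^2w\|_\infty\lesssim A^{-7}$. Since $\|\nabla w\|_{L^2L^\infty}\lesssim A^2$, \eqref{hyp w} holds again.

Undoing the scaling in the conclusion of Proposition~\ref{P:mass} gives the claims about $v$.
\end{proof}

Let $d_M=M\|u_M\|_{L^\infty L^2(I)}$, so that $d_M\le A$ and $\|d\|_{\ell^6}\le A^2$. We combine \eqref{F crude}, the dispersive estimate from $L^{16/15}$ to $L^{16}$, and Bernstein. For $s\le s'$ in $I$ and $t>s'$, this yields
\begin{equation}\label{far}
\Bigl\|\int_s^{s'}e^{i(t-\sigma)\Delta}P_MF(u(\sigma))\,d\sigma\Bigr\|_\infty\lesssim A^2\tilde d_MM^{-1/2}(t-s')^{-3/4}.
\end{equation}

\begin{lemma}[Inductive step]\label{L:step}
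Assume {\rm(a)} or {\rm(b)}. Then there is $t'$ in the middle third of $J$ such that {\rm(b)} holds with $N$, $t_0$, and $J$ replaced by $\kappa N$, $t'$, and $J'=[t',t'+\kappa^{-2}|J|]$.
\end{lemma}

\begin{proof}
Let $s=\inf J$ and $T=\kappa^6N^{-2}=\kappa^{-4}|J|$. In this proof, sums run over $N/\kappa<M\le\kappa N$. Write $F(u)=F(w)+G_1+G_2$ as in \eqref{G split}. Then Lemma~\ref{L:split}, \eqref{tame}, and Bernstein give
$$
\sum_MM\|P_MF(u)\|_{L^1L^2(J)}\lesssim A^2+\kappa A+\kappa^3A^5 .
$$
Also $u^{\rm lin}:=\sum_Me^{i(t-s)\Delta}u_M(s)$ has $L^2L^\infty$ norm at most $A^2$. By averaging, we find $t'$ in the middle third of $J$ with
\begin{gather*}
\|w\|_{L^2L^\infty(J')}\lesssim\kappa^{-1},\qquad\|u^{\rm lin}\|_{L^2L^\infty(J')}\lesssim A^2\kappa^{-1},\\
\sum_MM\|P_MF(u)\|_{L^1L^2([t'-T,t'])}\lesssim A^5\kappa^{-1}.
\end{gather*}

We now estimate $e^{i(t-t')\Delta}u_{\le\kappa N}(t')$ in $L^2L^\infty(J')$. By \eqref{w lin}, $w_{\le N/\kappa}(t')$ contributes $O(\kappa^{-1})$. By Strichartz and Bernstein, $v_{\le N/\kappa}(t')$ contributes $O(A\kappa^{-1})$. For the remaining frequencies we use Duhamel's formula from time $s$. The free term and the integral over $[t'-T,t']$ contribute $O(A^5\kappa^{-1})$, by the choice of $t'$. By \eqref{far}, the integral over $[s,t'-T]$ contributes $\lesssim\sum_MA^3(M^2T)^{-1/4}\lesssim A^3\kappa^{-1}$. The total is less than $A^{-20}$.
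\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:quiet}]
Iterating Lemma~\ref{L:step} produces intervals $J=J_0\supset J_1\supset\cdots$ with $|J_k|=KN_k^{-2}$, where $N_k=\kappa^kN$. Hypothesis (b) holds on $J_k$ for $k\ge1$. Let $t_1$ be the common point of these intervals. Then $[t_1-|J_k|/3,t_1]\subset J_k$ for all $k$. We have
$$
r=(P_{\le N}-P_{\le N/K})u(t_1)-i\sum_{M>N}\int_s^{t_1}e^{i(t_1-\sigma)\Delta}P_MF(u(\sigma))\,d\sigma .
$$
The first term is $O(A^{-1/4})$ in $\dot B^1_{2,1}$, by case (a) of Lemma~\ref{L:split}. We split the $M$th integral into the part over $I_M=[t_1-A^{50}M^{-2},t_1]\cap[s,t_1]$ and the rest.

For the first part, choose $k\ge1$ with $\kappa M\le N_k<\kappa^2M$. Then $I_M\subset J_k$. Let $M'=A^{100}M$. Lemma~\ref{L:split} on $J_k$ and Bernstein give
$$
\|u_{\le M'}\|_{L^2L^\infty(I_M)}\lesssim A^{-20}+|I_M|^{1/2}(M')^2A/N_k\lesssim A^{-20}.
$$
We apply \eqref{para} to $F(u_{\le M'})$, and \eqref{F high} with Bernstein to $F(u)-F(u_{\le M'})$. This gives
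$$
M\|P_MF(u)\|_{L^1L^2(I_M)}\lesssim A^{-40}\tilde d_M+A^{52}\sum_{\mu>M'}(M/\mu)^{3/4}d_\mu .
$$
The right side has $\ell^6$ norm $O(A^{-21})$. So these parts sum to $O(A^{-21})$ in $\dot B^1_{2,6}$, which suffices by Lemma~\ref{L:small}.

Let $r^M(t)$ be the free evolution of the rest of the $M$th integral. By Duhamel's formula, $\|r^M(t)\|_2\le2d_M/M$. Interpolating with \eqref{far}, we get for $t\ge t_1$
$$
\|r^M(t)\|_3\lesssim A^{2/3}\tilde d_MM^{-5/6}\bigl(t-t_1+A^{50}M^{-2}\bigr)^{-1/4}.
$$
Consequently $\|\sum_Mr^M\|_{Y([t_1,\infty))}\lesssim A^{2/3-50/12}\|d\|_{\ell^6}\lesssim A^{-3/2}$.
\end{proof}

\section{Spacetime bounds}\label{S:bounds}

Let $\eta_0>0$ be a sufficiently small absolute constant.

\begin{proposition}[Bound on one interval]\label{P:key}
Let $u$ be a smooth solution, and let $s_0\le0$, $T_*>1$, and $B\ge1$. Suppose that $\|u\|_{\cB([s_0,1])}\le B$ and
$$
\|e^{i(t-s_0)\Delta}u(s_0)\|_{X([0,T_*])}\le\eta_0,\qquad\|e^{it\Delta}u(0)\|_{X([1,T_*])}\le\eta_0 .
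$$
Then $\|u\|_{L^6_{t,x}([1,T_*])}\le C(B)$.
\end{proposition}

\begin{proof}
Write $u^{\rm lin}=e^{i(t-s_0)\Delta}u(s_0)$ and $c_M=M\|u_M(1)\|_2$. Given $A$, and with $C_0$ a large absolute constant, set
$$
L=\lceil C_0A^2\eta^{-2}\rceil\sim A^3\omega,\qquad\Lambda=\Lambda_0=2^{3L},\qquad\Lambda_{k+1}=\Lambda_k^{200}.
$$

\smallskip\noindent\emph{Step 1: Choice of $A$.}
Let $\theta>0$ be small and $k_0$ large, both depending on $B$. We claim that there is $A=2^k$ with $k_0\le k\le k_1(B)$ such that
\begin{equation}\label{choice}
\sum_{1/\Lambda_5\le M\le\Lambda_5}c_M^2\le\theta A^2 .
\end{equation}
This sum has $n_k\sim8^k\sqrt{k\log k}$ terms. Let $S(n)$ be the sum of the $n$ largest of the numbers $c_M^2$. Hardy's inequality in $\ell^3$ gives $\sum_n(S(n)/n)^3\lesssim B^6$. The intervals $[n_k,2n_k]$ have bounded overlap. So if \eqref{choice} fails for all $k_0\le k\le k_1$, then
$$
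\theta^3\sum_{k=k_0}^{k_1}\frac1{k\log k}\lesssim\sum_{k}\frac{S(n_k)^3}{n_k^2}\lesssim B^6 .
$$
This is false for $k_1$ large depending on $B$, which proves the claim. Fix such an $A$.

Let $I=[1,T]$ with $T\le\min(T_*,\Lambda^2)$. We make the bootstrap assumption that
\begin{equation}\label{boot}
u\text{ is $A$-bounded on }[s_0,T]\quad\text{and}\quad\sup_{t\in I}\sum_{1/\Lambda\le M\le\Lambda}M^2\|u_M(t)\|_2^2\le A^2 .
\end{equation}
For $T=1$ this holds with strict inequalities. In Steps 2--4 we show that \eqref{boot} always implies the strict inequalities. By continuity, it then holds for $T=\min(T_*,\Lambda^2)$.

\smallskip\noindent\emph{Step 2: No concentration above $\Lambda$.}
Fix $t\in I$. By \eqref{boot}, $\sum_{1/\Lambda\le M\le\Lambda}M\|u_M(t)\|_2\lesssim A\sqrt L$. Average the two quantities in the definition of a gap over $N\in[2^L,2^{2L}]$, or over $N\in[2^{-2L},2^{-L}]$. The averages are $O(A/\sqrt L)$ and $O(A\log A/\sqrt L)$, respectively. Since $C_0$ is large, each of these two ranges contains a gap at time $t$.

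Take a gap $N\in[2^L,2^{2L}]$. Apply Proposition~\ref{P:quiet} with $J=[t-KN^{-2},t]\subset[0,T]$ and $s=s_0$. The free evolution of $P_{\le N/K}u(t_1)$ has $X(J)$ norm $\lesssim|J|^{1/6}A(N/K)^{1/3}=AK^{-1/6}$. So the free evolution of $u(t_1)$ is $O(\eta_0)$ in $X([t_1,t])$. By Lemma~\ref{L:small} and the bound on $r$, the function $P_{>\Lambda}(u-u^{\rm lin})(t)$ is $O(\eta_0)$ in $L^{4,\infty}$. As $t\in I$ was arbitrary,
\begin{equation}\label{no conc}
u=u_{\le\Lambda}+u^{\rm lin}_{>\Lambda}+y,\qquad\|u^{\rm lin}_{>\Lambda}\|_{L^6_{t,x}(I)}+\|y\|_{L^\infty L^{4,\infty}(I)}\lesssim\eta_0 .
\end{equation}

\smallskip\noindent\emph{Step 3: Strichartz bounds for the high frequencies.}
In this step and the next, spacetime norms are over $I$. Put $a_M=c_M+M\|P_MF(u)\|_{\cN}$. This sequence is bounded because $u$ is smooth. We claim that for $k\in\{0,2\}$ and $\mu\ge\Lambda_{k+1}/8$,
\begin{equation}\label{smoothing}
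\bigl\||u_{\le\Lambda_k}|^2u_\mu\bigr\|_{L^{3/2}_{t,x}}\lesssim\Lambda_k^{-1}a_\mu/\mu .
\end{equation}

Let $V(x)=\sup_{t\in I}|u_{\le\Lambda_k}(t,x)|$, and let $Q$ run over the unit cubes. By Sobolev embedding on each cube, the equation, and Lemma~\ref{L:fixed},
$$
\Bigl(\sum_Q\|V\|_{L^\infty(Q)}^6\Bigr)^{1/6}\lesssim\|u_{\le\Lambda_k}(1)\|_{W^{1,6}}+\|\partial_tu_{\le\Lambda_k}\|_{L^1W^{1,6}}\lesssim\Lambda_k^6 .
$$
Let $f$ have frequency $\sim\mu$ and $\|f\|_2=1$, and put $n_Q=\|e^{it\Delta}f\|^2_{L^2(I\times Q)}$. The local smoothing estimate \cite{CS} states that $n_Q\lesssim\mu^{-1}$. Also $\sum n_Q=|I|\le\Lambda^2$. By H\"older,
$$
\|Ve^{it\Delta}f\|_{L^2_{t,x}}\lesssim\Lambda_k^6\Bigl(\sum_Qn_Q^{3/2}\Bigr)^{1/3}\lesssim\Lambda_k^7\mu^{-1/6}.
$$
Interpolating with the $L^\infty L^2$ bound gives $\|Ve^{it\Delta}f\|_{L^4L^2}\lesssim\Lambda_k^7\mu^{-1/12}$. The time exponents in $\cN$ are less than $4$. So Strichartz and the Christ--Kiselev lemma \cite{CK} yield $\|Vu_\mu\|_{L^4L^2}\lesssim\Lambda_k^7\mu^{-1/12}a_\mu/\mu$. Multiplying by $|I|^{5/12}\|V\|_6\lesssim\Lambda_k^7$ proves \eqref{smoothing}.

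Now insert \eqref{no conc} into \eqref{para}. We treat $u_{\le\Lambda}$ by \eqref{smoothing}. We pair the square of $u^{\rm lin}_{>\Lambda}$ with $u_\mu\in L^3_{t,x}$, and the square of $y$ with $u_\mu\in L^2L^{4,2}$. The same applies to their projections by $P_{\le M/16}$. We obtain
$$
a_M\le c_M+C\eta_0^2\sum_{\mu\ge M/8}\frac M\mu a_\mu\qquad(M\ge\Lambda_1).
$$
For $\Lambda_1/8\le M<\Lambda_1$ we have $a_M\le\Lambda_1^3$, by \eqref{F crude}. Lemma~\ref{L:rec}, applied to $a_M1_{M\ge\Lambda_1/8}$, gives $a_M\lesssim\tilde c_M+\Lambda_1^4M^{-3/4}$ for $M\ge\Lambda_1$. Hence
\begin{equation}\label{high}
\|a_M\|_{\ell^6(M\ge\Lambda_2)}+\|u_{>\Lambda_2}\|_{L^6_{t,x}}\lesssim B .
\end{equation}
Using \eqref{para} once more, now with $u=u_{\le\Lambda_2}+u_{>\Lambda_2}$, we get
\begin{equation}\label{F tail}
\|F(u)-F(u_{\le M/16})\|_{L^{3/2}_{t,x}}\lesssim B^3/M\qquad(M\ge\Lambda_3).
\end{equation}

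\smallskip\noindent\emph{Step 4: The energy of the window.}
Let $\lambda=\Lambda_4^{-10}$ and $U=u_{\le\Lambda_4}-u_{\le\lambda}$. As in the $I$-method \cite{CKSTT04}, the derivative of the truncated energy is given by a commutator:
$$
\frac d{dt}E(U)=\Re\langle U_t,\,\mathcal C_1+\mathcal C_2\rangle,
$$
where
$$
\mathcal C_1=F(u_{\le\Lambda_4})-P_{\le\Lambda_4}F(u),\qquad\mathcal C_2=F(U)-F(u_{\le\Lambda_4})+P_{\le\lambda}F(u).
$$
By Lemma~\ref{L:fixed}, $\|U_t\|_2\lesssim A^3\Lambda_4$ and $\|\mathcal C_2\|_2\lesssim A^3\lambda^{1/3}\Lambda_4^{2/3}$. So $\mathcal C_2$ changes the energy by $O(1)$ over $I$.

The operator $P_{\le\Lambda_4}$ fixes $F(u_{\le\Lambda_4/16})$, so \eqref{F tail} gives $\|\mathcal C_1\|_{L^{3/2}_{t,x}}\lesssim B^3/\Lambda_4$. For $M\ge\Lambda_3$, we use \eqref{high} for $\Delta u_M$. For $P_MF(u)$ we interpolate \eqref{F tail} with the case $r=\infty$ of \eqref{F crude}. This gives $\|\partial_tu_M\|_{L^3_{t,x}}\lesssim(AB)^{3/2}M$. For smaller $M$, Lemma~\ref{L:fixed} gives $\|\partial_tu_M\|_{L^3_{t,x}}\lesssim|I|^{1/3}A^3M^{5/3}$. Altogether $\|U_t\|_{L^3_{t,x}}\lesssim(AB)^{3/2}\Lambda_4$.

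By \eqref{choice} and the embedding $\dot B^1_{2,4}\subset L^4$, we have $E(U(1))\lesssim B^2\theta A^2$. Therefore
$$
\sup_{t\in I}E(U(t))\lesssim B^2\theta A^2+B^{9/2}A^{3/2}.
$$
With $\theta$ small and $k_0$ large, it follows that
$$
\sup_{t\in I}\sum_{4\lambda\le M\le\Lambda_4/2}M^2\|u_M(t)\|_2^2\le\tfrac12A^2 .
$$
Over the remaining frequencies, $M\|u_M\|_{L^\infty L^2}$ has $\ell^6$ norm $O(B)$. For high frequencies this is \eqref{high}. For $M<4\lambda$ it follows from \eqref{F crude}, which gives $M\|u_M(t)\|_2\le c_M+C|I|A^3M^2$. So the sums of squares in \eqref{boot} are at most $\frac12A^2+CB^2\log A$, and $\|u\|_{\cB([s_0,T])}\lesssim B+AL^{1/6}\ll A^2$. This closes the bootstrap.

In particular, for $T=\min(T_*,\Lambda^2)$, \eqref{high} and Lemma~\ref{L:fixed} give
$$
\|u\|_{L^6_{t,x}([1,T])}\lesssim B+\Lambda^{1/3}A\Lambda_2^{1/3}\le C(B).
$$

\smallskip\noindent\emph{Step 5: Later times.}
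Suppose $T_*>\Lambda^2$. By Step 2 there is a gap $N\in[2^{-2L},2^{-L}]$ at time $1$. Apply Proposition~\ref{P:quiet} with $J=[1,1+KN^{-2}]\subset[1,\Lambda^2]$ and $s=0$. By \eqref{F crude},
$$
\bigl\|P_{\le N/K}\bigl(u(t_1)-e^{it_1\Delta}u(0)\bigr)\bigr\|_{\dot B^1_{2,6}}\lesssim t_1A^3(N/K)^2\lesssim A^3/K .
$$
So the free evolution of $u(t_1)$ differs from $(P_{\le N/K}+P_{>N})e^{it\Delta}u(0)$ by $O(A^{-1/4})$ in $X([t_1,T_*])$. It is therefore $O(\eta_0)$ in this norm. Lemma~\ref{L:small} gives $\|u\|_{L^6_{t,x}([t_1,T_*])}\lesssim\eta_0$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
First let $u$ be smooth, with $\|u_0\|_{\dot B^1_{2,6}}\le B_0$. We show that $\|u\|_{L^6_{t,x}(\R)}\le C(B_0)$. By time reversal it suffices to treat $t\ge0$. Non-dyadic rescalings change our norms by at most an absolute factor, so we fix an absolute constant $\eta_1\ll\eta_0$.

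Divide $[0,\infty)$ into $C(B_0)$ intervals on which $\|e^{it\Delta}u_0\|_X\le\eta_1$. Let $[a,b]$ be one of them, and assume inductively that $\|u\|_{L^6_{t,x}([0,a])}\le C(B_0)$. By Lemma~\ref{L:persist}, $\|u(a)\|_{\dot B^1_{2,6}}\le C(B_0)$. So we can divide $[a,b]$ into $C(B_0)$ intervals $[a',b']$ on which $\|e^{i(t-a)\Delta}u(a)\|_X\le\eta_1$.

We bound $u$ on these in turn. On the first, Lemma~\ref{L:small} applies. On a later one, the bound already obtained on $[0,a']$ and Lemma~\ref{L:persist} give $\|u\|_{\cB([0,a'])}\le C(B_0)$. Translate and rescale so that $a$ and $a'$ become $0$ and $1$, and let $s_0$ be the image of the initial time. Then Proposition~\ref{P:key} gives $\|u\|_{L^6_{t,x}([a',b'])}\le C(B_0)$. This completes the induction.

If two solutions have $X(I)$ norms at most $S$, then \eqref{tri} and a subdivision of $I$ give
$$
\|u-u'\|_{X(I)}\le C(S)\|u(0)-u'(0)\|_{\dot B^1_{2,6}} .
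$$
By Lemma~\ref{L:persist}, every solution with $q\le6$ lies in $X$ locally in time. This proves uniqueness.

For existence, approximate $u_0\in\dot B^1_{2,q}$ by its frequency truncations. The corresponding smooth solutions are bounded in $X(\R)$, and hence Cauchy there. Their limit $u$ satisfies Duhamel's formula, and $u-e^{it\Delta}u_0\in C(\R;L^2)$ because $F(u)\in L^2_{t,x}$. The $\ell^q$ bounds of Lemma~\ref{L:persist} pass to the limit. They give $u\in C(\R;\dot B^1_{2,q})$ and \eqref{main bound}. They also show that the $\ell^q$ norm of $M\|P_MF(u)\|_{L^{3/2}_{t,x}(|t|\ge T)}$ tends to zero as $T\to\infty$. By Strichartz, $u$ scatters in $\dot B^1_{2,q}$.

Finally, let $u_+\in\dot B^1_{2,q}$ and $c_M=M\|P_Mu_+\|_2$. For large $T$, \eqref{tri} shows that
$$
u(t)=e^{it\Delta}u_++i\int_t^\infty e^{i(t-s)\Delta}F(u(s))\,ds
$$
has a unique small solution in $X([T,\infty))$. By \eqref{para} and Strichartz, the Picard iterates obey $M\|u_M\|_{L^3_{t,x}}\lesssim\tilde c_M$ uniformly, and so does their limit. Hence $u$ is a solution in $\dot B^1_{2,q}$ with asymptotic state $u_+$, and it extends globally by what we have proved. Any global solution with this asymptotic state solves the same integral equation and is small in $X([T,\infty))$ for large $T$. It therefore equals $u$. The case of $u_-$ follows by time reversal.
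\end{proof}

\end{document}
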